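\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\red}{\mathrm{red}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}
\title{Minimal singularities of adjoint classes and injectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold with pseudo-effective canonical class, and $\gamma$ any pseudo-effective $(1,1)$-class. We show that $K_X+\gamma$ contains a closed positive current whose Lelong numbers, along all divisors over $X$, are the minimal multiplicities of the class. The same holds after twisting $K_X$ by a klt current. We deduce Koll\'ar's injectivity theorem for nef line bundles of this form.
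\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a compact K\"ahler manifold, $L$ a line bundle and $D$ an effective divisor. All sections of $L+D$ on $D$ lift to $X$ exactly when the map
$$
H^q(X,\cO_X(L))\to H^q(X,\cO_X(L+D))
$$
is injective for $q=1$. Suppose $L=K_X+H$ and $D\in|mH|$. Extending a result of Tankeev~\cite{Tan}, Koll\'ar~\cite{Kol} proved injectivity for all $q$ if $X$ is projective and $H$ is semiample. Enoki~\cite{Eno} needed only a smooth semipositive metric on $H$. Esnault--Viehweg~\cite{EV} and Ambro~\cite{Amb} replaced positivity by the assumption that $D$ is supported by a normal crossings boundary.

Birational geometry, however, produces bundles $H$ which are merely nef, and for these injectivity can fail (Example~\ref{serre}). By Gongyo and Matsumura~\cite{GM}, it holds if $H$ has a semipositive singular metric with zero Lelong numbers. So we would like to know when numerical positivity is realized by a metric.

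Here is the general form of the question. Throughout, a \emph{current} is a closed positive $(1,1)$-current. A pseudo-effective class $\alpha\in H^{1,1}(X,\R)$ contains a current $R_{\min}(\alpha)$ with minimal singularities. For a prime divisor $E$ over $X$, let $\nu(R,E)$ be the generic Lelong number of the pull-back of $R$ along $E$. The \emph{minimal multiplicity} of Nakayama and Boucksom~\cite{Bou} is
$$
\sigma(\alpha,E)=\lim_{\epsilon\to 0^+}\nu(R_{\min}(\alpha+\epsilon\omega),E),
$$
where $\omega$ is a K\"ahler class. We have $\sigma(\alpha,E)\le\nu(R_{\min}(\alpha),E)$. Equality holds if $\alpha$ is big, but not in general.

A current $T=dd^c\phi_T$ is \emph{klt} if $e^{-\phi_T}$ is locally integrable. Examples are $T=0$, smooth semipositive forms, and klt boundaries. We say that $\alpha$ is \emph{of adjoint type} if, for some $c>0$,
$$
c\alpha=K_X+\{T\}+\gamma,
$$
where $T$ is a klt current, and both $K_X+\{T\}$ and $\gamma$ are pseudo-effective. Our main result is the following.

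\begin{thm}\label{main}
Let $\alpha$ be a class of adjoint type on a compact K\"ahler manifold $X$. Then
$$
\nu(R_{\min}(\alpha),E)=\sigma(\alpha,E)
$$
for every prime divisor $E$ over $X$. In particular, if $\alpha$ is nef, it contains a current all of whose Lelong numbers are zero.
\end{thm}

The class $\gamma$ need not be rational or nef, and its singularities are unrestricted. If $K_X$ is pseudo-effective, that is, if $X$ is not uniruled~\cite{Ou}, the theorem applies to $K_X+B$ for every effective $B$, log canonical or not. If $-K_X$ contains a klt current, it applies to every pseudo-effective class on $X$.

\begin{thm}\label{inj}
Let $H$ be a nef $\Q$-line bundle of adjoint type on a compact K\"ahler manifold $X$. Let $B$ be an effective $\Q$-divisor, and $L$ a line bundle with $L\sim_\Q K_X+B+H$. Let $D$ be an effective divisor with $D\sim_\Q mH$ for some rational $m>0$. Then
$$
H^q(X,\cO_X(L)\otimes\cJ(B))\to H^q(X,\cO_X(L+D)\otimes\cJ(B))
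$$
is injective for all $q$.
\end{thm}

The closest earlier result is due to OpenAI~\cite{O1}: if $(X,B)$ is a projective klt pair with rational boundary and $K_X+B$ is nef, its minimal metrics have zero Lelong numbers on log resolutions. That paper also contains an $H^1$-injectivity theorem. Cao and P\u aun~\cite{CP} gave a pointwise version of the first statement, with a proof based on sections of $m(K_X+B)+A$ for $A$ ample. For rational classes, further cases follow from the abundance theorems announced in~\cite{O2,O3}. Our hypothesis on $K_X+\{T\}$ is modelled on the generalized abundance conjecture of Lazi\'c and Peternell~\cite{LP}. Theorem~\ref{main} treats transcendental classes, classes which are not nef, and boundaries of arbitrary singularities, where semiampleness cannot be expected. Its proof uses none of these results.

The idea is as follows. If $\nu>\sigma$, we find K\"ahler metrics on modifications of $X$, and divisors $G$ of degree bounded away from zero. Minimality of the current forces the logarithmic potential of $G$ to stay bounded outside sets whose volume tends to zero. A Bochner inequality shows that this is impossible as soon as the negative part of the Ricci curvature is bounded in $L^1$. We get this bound from the existence of minimal models for big generalized K\"ahler pairs, proved in a recent preprint of Hacon and Xie~\cite{HX}.

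We take from Guo--Phong--Song--Sturm~\cite{GPSS} the use of auxiliary Monge--Amp\`ere equations to prove Sobolev inequalities. Controlling the canonical degree of nef approximations is also the purpose of special Fujita approximations~\cite{Tru}. To our recollection, volume-normalized Monge--Amp\`ere equations and a Bochner estimate are applied to Lelong numbers in OpenAI's K\"ahler manuscripts as well. We have not compared the details, and claim no priority for that idea.

Section 1 states the results we use. Section 2 contains the Bochner estimate, and Section 3 applies it to sequences of modifications. Theorem~\ref{main} is proved in Section 4. Section 5 gives the applications and examples, and Section 6 lists some questions which we leave open.

\section{Preliminaries}

\subsection{Conventions}
Manifolds are connected. We fix $X$ of dimension $n\ge2$, the case of curves being trivial, and a K\"ahler form $\omega$. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Divisors have real coefficients, and we often write a divisor or a closed form for its class.

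A \emph{model} of $X$ is a composition $Y\to X$ of blow-ups with smooth centers. Classes, currents and divisors keep their names when pulled back to higher models. Every model carries an effective exceptional divisor $F_0$ such that $\omega-F_0$ is a K\"ahler class. A current on $Y$ whose class comes from $X$ is the pull-back of a current on $X$. We put $k_E=\ord_EK_{Y/X}$.

The function $\sigma(\cdot,E)$ is homogeneous and subadditive, and vanishes on nef classes. The number $\nu(R,E)$ is upper semicontinuous under weak limits.

\subsection{Regularization}
\begin{lem}[Demailly {\cite{Dem92}, \cite[Chapter 13]{Dem12}}]\label{reg}
Let $R=\xi+dd^c\rho$ be a current on a compact K\"ahler manifold $(X,\omega)$, with $\xi$ smooth.
\begin{itemize}
\item[1)] For $\epsilon>0$, there is an effective divisor $N$ on some model such that $\{R\}+\epsilon\omega-N$ is nef, and
$$
\nu(R,E)-\epsilon(k_E+1)\le\ord_EN\le\nu(R,E)
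$$
for every $E$ over $X$.
\item[2)] There are smooth $\rho_k$ decreasing to $\rho$, with $\xi+dd^c\rho_k\ge-\lambda_k\omega$. Here the $\lambda_k\geq 0$ are continuous, decrease with $k$, and tend to zero wherever the Lelong number of $R$ is zero.
\end{itemize}
\end{lem}

In 1), one takes for $mN$ the divisor obtained by resolving the multiplier ideal $\cJ(mR)$, with $m\gg0$. If $R$ is a K\"ahler current, we may apply 1) to $R-\epsilon\omega$, and then $\{R\}-N$ is nef.

\subsection{Zariski decompositions}
We use the negativity lemma~\cite[Lemma 1.3]{Wan}: if $g$ is a proper bimeromorphic morphism of normal spaces, $-F$ is a $g$-nef $\R$-Cartier divisor and $g_*F\ge0$, then $F\ge0$.

\begin{lem}\label{zar}
Let $Y$ be a compact K\"ahler manifold, $B$ a simple normal crossings divisor with coefficients in $[0,1)$, and $\beta$ a nef class. Suppose $D=K_Y+B+\beta$ is big. On every sufficiently high model $W$ of $Y$ we have
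$$
D=P+N,
$$
with $P$ nef and big and $N$ effective, both pulled back from a fixed model. There is a set $\cE$ of prime divisors of $W$, containing the components of $N$ and the divisors exceptional over $Y$, such that:
\begin{itemize}
\item[1)] $F\cdot P^{n-1}=0$ for $F\in\cE$.
\item[2)] Suppose $cP+N_1=P_2+N_2$ as classes, where $c\in\R$, $P_2$ is nef, $N_2$ is effective, and $N_1$ is supported by $\cE$. Then $N_1\le N_2$.
\end{itemize}
\end{lem}

\begin{proof}
By~\cite[Theorem 1.1]{HX}, a compact K\"ahler generalized klt pair with big adjoint class has a log terminal model. So we have a bimeromorphic map $Y\dashrightarrow Y'$ which extracts no divisors, such that the transform $D'$ of $D$ is nef and discrepancies do not decrease. Let $g\colon W\to Y'$ resolve this map. Take $P=g^*D'$, and let $\cE$ consist of the $g$-exceptional divisors. Then $D=P+N$ with $N$ effective and $g$-exceptional, and 1) is clear. The negativity lemma for $N_2-N_1$ gives 2). Finally, Lemma~\ref{reg} writes $D$ as a nef and big class plus an effective divisor, so $P$ is big by 2).
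\end{proof}

\subsection{Volumes}
\begin{lem}\label{vol}
Let $p$ and $p'=p+G$ be K\"ahler classes, with $G$ an effective divisor. Let $b>1$. If
$$
\Bigl(1+\frac{G\cdot p^{n-1}}{p^n}\Bigr)^{-n}>1-b^{-n},
$$
then $p'-bG$ is pseudo-effective.
\end{lem}

\begin{proof}
The Khovanskii--Teissier inequality gives $p^n>(1-b^{-n})\,p'^n$. Let $\eta\in p$ and $\eta'\in p'$ be K\"ahler forms, and write $\eta+[G]=\eta'+dd^cu$ with $u\le0$. The non-pluripolar mass of $u$ is $p^n$. By~\cite[Lemma 4.3]{DDL}, if $u\le0$ is $\eta'$-psh with mass greater than $(1-b^{-n})\,p'^n$, then $bu$ lies above some $\eta'$-psh function. This function defines a current in $p'$ which dominates $b[G]$.
\end{proof}

\subsection{An adapted measure}\label{meas}
Let $T$ be a klt current, and $S$ a current in $K_X+\{T\}$. We can choose local potentials such that
$$
\mu=e^{\phi_S-\phi_T}\,|dz_1\wedge\cdots\wedge dz_n|^2
$$
is a well defined probability measure on $X$. By openness~\cite{GZ}, there is $\delta>0$ such that $e^{-\phi_T}\in L^{r}_{\rm loc}$ for $r=(1-2\delta)^{-1}>1$. Hence $\mu$ has density in $L^r$, on $X$ and on each of its models, and
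\begin{equation}\label{klt}
\nu(T,F)\le(1-2\delta)(k_F+1)
\end{equation}
for every $F$ over $X$. Given $C_0>0$, Skoda's uniform integrability theorem and H\"older's inequality yield a constant $C$ such that
\begin{equation}\label{tail}
\mu(\phi<-s)\le Cs^{-2n}\qquad(s>0)
\end{equation}
for all $C_0\omega$-psh functions $\phi$ on $X$ with $\sup\phi=0$.

\section{The potential of a divisor}

Let $(W,\eta)$ be a compact K\"ahler manifold of dimension $n$. Put $V=\int\eta^n$ and $\mu_\eta=\eta^n/V$. Integrals in this section are taken against $\mu_\eta$. We write $\Delta f=\tr_\eta dd^cf$, so that $\int f\Delta f=-\int|\partial f|^2$, and $\deg G=n\,G\cdot\eta^{n-1}/V$.

\begin{prop}\label{boch}
Let $G\neq0$ be an effective divisor, and $\Lambda<\Lambda'$ positive numbers. Suppose $\Ric(\eta)\ge-\Theta$ for a continuous form $\Theta\ge0$, and that
$$
\int\tr\Theta,\qquad\deg G,\qquad\deg G_{\red},\qquad-n(n-1)\,G^2\cdot\eta^{n-2}/V
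$$
are all at most $\Lambda$. Then there is a function $h\ge0$ with the following properties.
\begin{itemize}
\item[1)] $dd^ch=\vartheta-[G]$, with $\vartheta$ smooth and $\tr\vartheta\ge0$.
\item[2)] $\mu_\eta(h\ge1)\le\Lambda/\Lambda'$.
\item[3)] For $r\ge0$ there is a constant $C$, depending only on $r,\Lambda,\Lambda'$, such that for all $N\ge1$
$$
\deg G\le(\Lambda'+2N)\,\mu_\eta(h>r)+\frac{C}{\log(1+N)}.
$$
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: construction.} Let $G=\sum g_iG_i$, and let $s_i$ be the canonical section of $\cO(G_i)$, with $|s_i|\le1$ in a smooth metric. Put $h_0=-\sum g_i\log|s_i|^2$ and $dd^ch_0=\vartheta_0-[G]$. Choose a smooth odd nondecreasing function $b$, positive on $(0,\infty)$ and equal to $\Lambda'$ on $[1,\infty)$. Let $\tilde b$ be a primitive. The convex functional
$$
f\mapsto\int\Bigl(\tfrac12|\partial f|^2+\tilde b(f+h_0)-f\tr\vartheta_0\Bigr)
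$$
is coercive on $W^{1,2}$, by the Poincar\'e inequality and because $\int\tr\vartheta_0=\deg G<\Lambda'$. A minimizer solves $\Delta f=b(f+h_0)-\tr\vartheta_0$. The right hand side is bounded, so $f$ is continuous. Then $b(f+h_0)$ is constant near $G$, and elliptic regularity shows that $f$ is smooth.

Set $h=f+h_0$ and $\vartheta=\vartheta_0+dd^cf$, so $\tr\vartheta=b(h)$. At a minimum point of $h$ we have $b(h)=\Delta h\ge0$. Hence $h\ge0$, and 1) holds. From $\int b(h)=\deg G$ we get 2). Since $\vartheta$ represents the class of $G$,
\begin{equation}\label{hess}
\int|\vartheta|^2=\int(\tr\vartheta)^2-n(n-1)\frac{G^2\cdot\eta^{n-2}}{V}\le\Lambda'^2+\Lambda.
\end{equation}

\emph{Step 2: a Bochner inequality.} On $W\setminus G$ put $Q=|\partial h|^2$ and $\ell=\log(1+Q)$. Use covariant derivatives in a unitary frame, and sum over repeated indices. Then $Q_k=x_k+y_k$, where
$$
x_k=h_{ik}h_{\bar i},\qquad y_k=h_ih_{\bar ik}.
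$$
We have
\begin{align*}
\nabla_{\bar k}x_k&=|h_{ik}|^2+(\Delta h)_ih_{\bar i}+\Ric(\partial h,\partial h),\\
\nabla_{\bar k}y_k&=|\vartheta|^2+h_i(\Delta h)_{\bar i}.
\end{align*}
The third order terms cancel in the real part of the difference, so
$$
\operatorname{Re}\nabla_{\bar k}\frac{x_k-y_k}{1+Q}
=\frac{|h_{ik}|^2+\Ric(\partial h,\partial h)-|\vartheta|^2}{1+Q}-\frac{|x|^2-|y|^2}{(1+Q)^2}.
$$
As $|x|^2\le Q|h_{ik}|^2$, this is at least $-\tr\Theta-|\vartheta|^2$. Put $z=y/(1+Q)$, so that $(x-y)/(1+Q)=\partial\ell-2z$. We obtain
\begin{equation}\label{bo}
\Delta\ell\ge2\operatorname{Re}\nabla_{\bar k}z_k-\tr\Theta-|\vartheta|^2
\qquad\text{on }W\setminus G.
\end{equation}
Note that $|z|\le|\vartheta|$ and $|z|\sqrt Q\le|\vartheta|$.

The function $v=\ell+\sum\log|s_i|^2$ is bounded above. Off $G$, its Laplacian is at least the divergence of a bounded vector field plus a continuous function. Up to a constant, this lower bound is the Laplacian on $W$ of a continuous function. Since $G$ is polar, the inequality for $v$ extends across $G$. By the Poincar\'e--Lelong formula, \eqref{bo} holds on $W$ in the sense of distributions, once we subtract from its right hand side the trace measure of $[G_{\red}]$. This measure has mass $\deg G_{\red}$.

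\emph{Step 3: uniform integrability of $Q$.} Choose $\chi\ge0$ smooth, concave and nondecreasing on $[0,\infty)$, with $\chi''\le-1$ on $[r,r+1]$, and equal to a constant $\chi_\infty$ on $[r+2,\infty)$. Then $\chi(h)$ is smooth on $W$, and $\Delta\chi(h)=\chi''Q+\chi'b(h)$. Testing the inequality of Step 2 against $\chi(h)$ gives
$$
\int(-\chi'')\,Q\ell\le\Lambda'\int\chi'\ell+2\int\chi'|\vartheta|
+\chi_\infty\Bigl(\int\tr\Theta+\int|\vartheta|^2+\deg G_{\red}\Bigr).
$$
Moreover $\ell\le Q$, and by 1)
$$
\int\chi'Q=\chi_\infty\deg G-\int\chi(h)b(h)\le\chi_\infty\Lambda.
$$
Together with \eqref{hess}, this bounds $\int_{r\le h\le r+1}Q\log(1+Q)$ in terms of $r,\Lambda,\Lambda'$.

\emph{Step 4.} Let $\xi$ be smooth, equal to $0$ on $(-\infty,r]$ and to $1$ on $[r+1,\infty)$, with $0\le\xi'\le2$. By 1),
$$
\deg G=\int\xi(h)b(h)+\int\xi'(h)Q\le\Lambda'\mu_\eta(h>r)+2\int_{r<h<r+1}Q.
$$
Split the last integral according to whether $Q\le N$ or $Q>N$. Step 3 then gives 3).
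\end{proof}

\section{Sequences of models}

Let $S,T,\mu$ be as in Paragraph~\ref{meas}. Let $R$ be a current on $X$, let $a$ be a smooth form in its class, and let $c,\Lambda>0$. For each $j\ge1$, suppose we are given:
\begin{itemize}
\item a number $\epsilon_j>0$, with $\epsilon_j\to0$;
\item a current $R_j$ on $X$ in the class of $a_j=a+\epsilon_j\omega$;
\item a model $W_j$ and a K\"ahler class $p_j$ on it;
\item effective divisors $\Xi_j$, $\Gamma_j$ and $G_j\ne0$ on $W_j$.
\end{itemize}

\begin{prop}\label{seq}
Assume the following.
\begin{itemize}
\item[a)] $a_j=p_j+\Xi_j$ in cohomology, $R_j\ge[\Xi_j+cG_j]$ on $W_j$, and $R_j\to R$.
\item[b)] If $R'_j$ are currents in the classes of $a_j$ with $R'_j\ge[\Xi_j]$, then every limit point of $(R'_j)$ is at least as singular as $R$.
\item[c)] $T+[\Gamma_j]\ge[K_{W_j/X}]$ on $W_j$.
\item[d)] Each of the numbers
$$
(\{S\}+\Gamma_j)\cdot p_j^{n-1},\quad G_j\cdot p_j^{n-1},\quad(G_j)_{\red}\cdot p_j^{n-1},\quad-G_j^2\cdot p_j^{n-2}
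$$
is at most $\Lambda p_j^n$.
\end{itemize}
Then $G_j\cdot p_j^{n-1}/p_j^n\to0$.
\end{prop}

We prove three lemmas first. Measures on different models are identified outside the exceptional sets.

\begin{lem}\label{metric}
There are K\"ahler forms $\eta_j\in p_j$ such that $\mu_j=\eta_j^n/p_j^n$ satisfies
$$
e_j:=\sup_A|\mu_j(A)-\mu(A)|\to0,
$$
and $\Ric(\eta_j)\ge-\Theta_j$, with $\Theta_j\ge0$ continuous and $\int\tr\Theta_j\,d\mu_j\le n\Lambda+1$.
\end{lem}

\begin{proof}
Fix $j$, drop it from the notation, and choose a K\"ahler form $\omega_W$. By c), both
$$
R^+=S+[\Gamma],\qquad R^-=T+[\Gamma]-[K_{W/X}]
$$
are positive. Write $R^\pm=\xi^\pm+dd^c\rho^\pm$, with $\rho^\pm\le0$. Then $\mu=e^{\rho^+-\rho^-}dV$, where $dV$ is a smooth volume form with Ricci form $\xi^--\xi^+$. The density lies in $L^r$, with $r>1$.

Take $\rho_k^\pm$ and $\lambda_k^\pm$ from Lemma~\ref{reg}.2). By monotone convergence, we can choose $l=l(k)\ge k$ such that $f_k=e^{\rho^+_l-\rho^-_k}$ tends to $e^{\rho^+-\rho^-}$ in $L^r$. By Yau's theorem~\cite{Yau}, there is a K\"ahler form $\eta_{(k)}\in p$ whose volume form is proportional to $f_k\,dV$. Its normalized volume form tends to $\mu$ in total variation. With $\lambda_k=\lambda_k^++\lambda_k^-$, we have
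$$
\Ric(\eta_{(k)})\ge-\Theta_{(k)},\qquad\Theta_{(k)}=\xi^++dd^c\rho_l^++\lambda_k\omega_W\ge0.
$$
In view of d), it remains to show that $\int\lambda_k\,\omega_W\wedge\eta_{(k)}^{n-1}\to0$.

By Ko\l odziej's estimate~\cite{Kolo}, the normalized potentials of $\eta_{(k)}$ are bounded independently of $k$. The Chern--Levine--Nirenberg inequality then bounds $\int|\rho^++\rho^-|\,\omega_W\wedge\eta_{(k)}^{n-1}$. Fix $\epsilon,N>0$. The compact sets $\{\lambda_k\ge\epsilon\}$ decrease to a subset of $\{\rho^++\rho^-=-\infty\}$. For large $k$ they lie in the open set $\{\rho^++\rho^-<-N\}$, which has measure $O(1/N)$ uniformly in $k$. This proves the claim. We take $\eta_j=\eta_{(k)}$ with $k$ large.
\end{proof}

From now on, $\Delta$, gradients and integrals on $W_j$ refer to $\eta_j$ and $\mu_j$. The current $\eta_j+[\Xi_j]$ comes from $X$. We write it as $a_j+dd^c\varphi_j$, with $\sup\varphi_j=0$.

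\begin{lem}\label{cap}
There is a constant $C$, independent of $j$, with the following property. Let $\zeta\in W^{1,2}(W_j)$, $0\le\zeta\le1$, and $m=\mu_j(\zeta=1)$. If $m\geq 8e_j$, then
$$
m^{1-\frac1{2n}}\le C\int(\zeta^2+|\partial\zeta|^2).
$$
\end{lem}

\begin{proof}
We may assume $m>0$. Let $g>0$ be smooth, with $\int g=1$, and at $L^1$-distance at most $1/8$ from $m^{-1}1_{\{\zeta=1\}}$. By Yau's theorem, solve $(\eta_j+dd^cv)^n=g\,\eta_j^n$ with $\eta_j+dd^cv>0$. The inequality between arithmetic and geometric means gives
$$
\Delta v\ge ng^{1/n}-n.
$$
The function $\varphi_j+v$ is $a_j$-psh on $X$. Normalize $v$ so that its supremum is zero. Applying \eqref{tail} to $\varphi_j$ and $\varphi_j+v$, we find a uniform $C_1\ge1$ such that $s=C_1m^{-1/2n}$ satisfies $\mu(|v|>s)\le m/8$. Then $\mu_j(|v|>s)\le m/4$. So the set where $\zeta=1$, $|v|\le s$ and $g\ge1/2m$ has measure at least $m/2$.

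Testing $\Delta v\ge-n$ against $\min((v-s)_+,s)$ gives
$$
\int_{s<v<2s}|\partial v|^2\le ns\,\mu_j(v>s)\le nsm/4.
$$
Let $\rho$ be the continuous function on $\R$ which vanishes outside $[-2s,2s]$, has slope $1/s$ on $[-2s,s]$, and has slope $-3/s$ on $[s,2s]$. Then $0\le\rho\le3$, and $\rho\ge1$ on $[-s,s]$. Multiply the lower bound for $\Delta v$ by $\zeta^2\rho(v)$ and integrate by parts:
\begin{align*}
n\int\zeta^2\rho(v)g^{1/n}\le{}&3n\int\zeta^2+\frac4s\int_{s<v<2s}|\partial v|^2\\
&+\int_{|v|<2s}\Bigl(6\zeta|\partial\zeta||\partial v|-\frac1s\zeta^2|\partial v|^2\Bigr).
\end{align*}
The last integrand is at most $9s|\partial\zeta|^2$. Therefore
$$
n\,\frac m2\,(2m)^{-1/n}\le3n\int\zeta^2+nm+9s\int|\partial\zeta|^2.
$$
Since $m\le\int\zeta^2$ and $s\ge1$, the lemma follows.
\end{proof}

\begin{lem}\label{dg}
There is $m_0>0$ with the following property. Let $u_j$ be quasi-psh functions on $W_j$ with $\Delta u_j\ge-n$. If $\limsup_j\mu_j(u_j>t_0)\le m_0$, then $\mu_j(u_j>t_0+1)\to0$.
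\end{lem}

\begin{proof}
Put $m(t)=\limsup_j\mu_j(u_j>t)$. For $0<r\le1$, let $\zeta=\min(1,(u_j-t)_+/r)$. The function $\max(u_j,t-1)$ is bounded and quasi-psh, hence lies in $W^{1,2}$, and its Laplacian is at least $-n$. Testing against $\zeta$ gives
$$
\int|\partial\zeta|^2\le\frac nr\,\mu_j(u_j>t).
$$
Since $e_j\to0$, Lemma~\ref{cap} implies
$$
m(t+r)\le\bigl(C'm(t)/r\bigr)^{\frac{2n}{2n-1}},
$$
with $C'=(n+1)C$. Iterate with $r=2^{-1},2^{-2},\dots$. The exponent exceeds $1$, so $m(t_0+1)=0$ provided $m(t_0)$ is small enough in terms of $C'$ and $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{seq}]
It is enough to show that every subsequence has a further subsequence along which the claim holds. Write $R_j=a_j+dd^c\rho_j$, with $\sup\rho_j=0$, and put $w_j=\varphi_j-\rho_j$. We may assume that $\varphi_j\to\varphi$ and $\rho_j\to\rho$ in $L^1(X)$. By a) and b), $\varphi\le\rho+C_0$ for some constant $C_0$. Hence
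\begin{equation}\label{gap}
\mu_j(w_j>C_0+1)\to0.
\end{equation}

By d) and Lemma~\ref{metric}, Proposition~\ref{boch} applies to $(W_j,\eta_j,G_j)$ with the constant $\Lambda_1=n^2\Lambda+1$. Choose $\Lambda'>\Lambda_1$ with $\Lambda_1/\Lambda'\le m_0/2$, and let $h_j$ be the resulting functions. Put $u_j=ch_j-w_j$. By a),
$$
dd^cu_j=c\vartheta_j-\eta_j+\bigl(R_j-[\Xi_j+cG_j]\bigr)\ge c\vartheta_j-\eta_j.
$$
So $u_j$ agrees almost everywhere with a quasi-psh function, and $\Delta u_j\ge-n$.

We have $u_j\le ch_j-\varphi_j$. By Proposition~\ref{boch}.2) and \eqref{tail}, there is $t_0>0$ with $\limsup\mu_j(u_j>t_0)\le m_0$. Lemma~\ref{dg} gives $\mu_j(u_j>t_0+1)\to0$. Combined with \eqref{gap}, this shows that $\mu_j(h_j>r)\to0$ for some fixed $r$. In Proposition~\ref{boch}.3), let $j\to\infty$ and then $N\to\infty$. We obtain $\deg G_j\to0$.
\end{proof}

\section{Minimal singularities}

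The following inequality is the main step. On its right hand side, $\gamma$ enters only through its minimal multiplicity.

\begin{thm}\label{key}
Let $T$ be a klt current, $S$ a current in $K_X+\{T\}$, and $\gamma$ a pseudo-effective class. Put $\alpha=K_X+\{T\}+\gamma$. Then
$$
\nu(R_{\min}(\alpha),E)\le\nu(S,E)+\sigma(\gamma,E)
$$
for every prime divisor $E$ over $X$.
\end{thm}

\begin{proof}
\emph{Step 1: the current $R$.} Put $\epsilon_j=1/(j+1)$. Apply Lemma~\ref{reg}.1) to $T$ and to $R_{\min}(\gamma+\epsilon_j\omega)$. We get effective divisors $N'_j$, $N''_j$ on a model $Y_j$, such that
$$
\beta'_j=\{T\}+\epsilon_j\omega-N'_j,\qquad\beta''_j=\gamma+2\epsilon_j\omega-N''_j
$$
are nef. We may assume that $E$ lies on $Y_1$, that $Y_{j+1}$ dominates $Y_j$, and that $K_{Y_j/X}+N'_j$ has simple normal crossings support. Write
$$
K_{Y_j/X}-N'_j=A_j-B_j,
$$
with $A_j,B_j$ effective and without common components. Then $A_j$ is exceptional over $X$. By \eqref{klt}, the coefficients of $B_j$ are at most $1-2\delta$. With $M_j=N''_j-A_j$, define
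\begin{equation}\label{D}
\begin{aligned}
D_j&=K_{Y_j}+B_j+\beta'_j+\beta''_j\\
&=\{S\}+\epsilon_j\omega+A_j+\beta''_j\ =\ \alpha+3\epsilon_j\omega-M_j.
\end{aligned}
\end{equation}
This class is big.

For a prime divisor $F$ on some $Y_i$, set
$$
m_F=\sigma(\gamma,F)-(k_F-\nu(T,F))_+.
$$
By Lemma~\ref{reg}.1), $\ord_FM_j\le m_F$ for $j\ge i$, and $\ord_FM_j\to m_F$.

Let $\cC$ be the set of currents $R'\in\alpha$ with $\nu(R',F)\ge m_F$ for all such $F$. It contains $S+R_{\min}(\gamma)$. It is weakly closed, and stable under taking maxima of potentials. So the upper envelope of its nonpositive potentials defines a current $R\in\cC$, and every member of $\cC$ is at least as singular as $R$. It suffices to bound $\nu(R,E)$. Suppose, to the contrary, that
$$
2\lambda:=\nu(R,E)-\nu(S,E)-\sigma(\gamma,E)>0.
$$
Fix $t\ge1$ with $t\lambda\ge k_E+\nu(S,E)+2$. In Steps 2--4 we take $j$ large and drop it from the notation.

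\emph{Step 2: the first decomposition.} Let $D=P^*+N^*$ be given by Lemma~\ref{zar}. Apply Lemma~\ref{reg}.1) to $S$, and compare with \eqref{D} by Lemma~\ref{zar}.2). We obtain $\ord_EN^*\le\ord_EA+\nu(S,E)$. Hence
\begin{equation}\label{Nstar}
\ord_EN^*\le k_E+\nu(S,E),\qquad\ord_E(M+N^*)\le\sigma(\gamma,E)+\nu(S,E).
\end{equation}
The divisor $M+N^*$ has effective push-forward to $X$, and its negative is nef over $X$. So $M+N^*\ge0$.

Choose a K\"ahler current $R^0\in D$ on $Y$. Since the negative part of $M$ is exceptional, $R^0+[M]$ is the pull-back of a positive current on $X$. Put
$$
\tilde R=(1-\epsilon)(R+3\epsilon\omega)+\epsilon(R^0+[M]).
$$
Then $\tilde R\to R$ as $j\to\infty$. Because $R\in\cC$, the difference $\tilde R-[M]$ is a K\"ahler current in $D$. By Lemma~\ref{reg}.1) on $Y$, we can write $D=Q+\tilde N$ on a model $Z$ of $Y$, with $Q$ nef, $\tilde N$ effective, and
$$
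\tilde R\ge[M+\tilde N],\qquad\ord_E(M+\tilde N)\ge\nu(\tilde R,E)-\epsilon.
$$
We take $Z$ high enough to carry $P^*$ and $N^*$. By Lemma~\ref{zar}.2), $H=\tilde N-N^*$ is effective. Using \eqref{Nstar}, we have for large $j$
\begin{equation}\label{H}
P^*=Q+H,\qquad\tilde R\ge[M+N^*+H],\qquad\ord_EH\ge\lambda.
\end{equation}

\emph{Step 3: the second decomposition.} We may assume that $K_{Z/Y}+B+H$ has simple normal crossings support. Write $K_{Z/Y}-B=A'-B'$, with $A',B'$ effective and without common components. Then $A'$ is exceptional over $Y$, and the coefficients of $B'$ are at most $1-2\delta$. Split
$$
tH=B''+G^0,\qquad B''=\min(tH,\delta H_{\red}),
$$
the minimum being taken coefficientwise on $Z$. Consider the class
$$
D'=K_Z+(B'+B'')+(\beta'+\beta''+tQ).
$$
Since $K_Z+B'+\beta'+\beta''=D+A'$, it has three further expressions:
\begin{align}
D'&=(1+t)P^*+(N^*+A')-G^0\label{e1}\\
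&=(P^*+tQ)+(N^*+A'+B'')\label{e2}\\
&=\{S\}+A+A'+B''+(\epsilon\omega+\beta''+tQ).\label{e3}
\end{align}
It is big, so Lemma~\ref{zar} gives $D'=P+N$ on a model $W$ of $Z$. Define the divisor
$$
G=N+G^0-N^*-A'.
$$
By \eqref{e1}, $(1+t)P^*=P+G$. We claim that
\begin{equation}\label{G}
0\le G\le tH,\qquad\ord_EG\ge1.
\end{equation}
Indeed, \eqref{e1} reads $(1+t)P^*+(N^*+A')=P+(N+G^0)$. Lemma~\ref{zar}.2) for $D$ gives $G\ge0$. Lemma~\ref{zar}.2) for $D'$, applied to \eqref{e2}, gives $N\le N^*+A'+B''$, which means $G\le tH$. Finally $\ord_EA'=0$, so
$$
\ord_EG\ge t\lambda-\delta-k_E-\nu(S,E)\ge1.
$$

\emph{Step 4: intersection numbers.} The class $P-P^*=tQ+(tH-G)$ is pseudo-effective. So $P^*\cdot P^{n-1}\le P^n$. Since $G=(1+t)P^*-P$ is a difference of nef classes, we get
$$
G\cdot P^{n-1}\le tP^n,\qquad-G^2\cdot P^{n-2}\le2(1+t)P^n.
$$
Put $\Gamma=A+A'+K_{W/Z}$. Then $K_{W/X}=\Gamma-B'+N'$. As $T\ge[N']$, we have $T+[\Gamma]\ge[K_{W/X}]$.

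By Lemma~\ref{zar}.1), $D'\cdot P^{n-1}=P^n$ and $K_{W/Z}\cdot P^{n-1}=0$. All terms of \eqref{e3} are pseudo-effective, hence
$$
(\{S\}+\Gamma)\cdot P^{n-1}\le P^n,\qquad B''\cdot P^{n-1}\le P^n.
$$
Let $F$ be a component of $G$ with $F\cdot P^{n-1}>0$. It is neither a component of $N$ nor exceptional over $Z$. Since $G\le N+G^0$, it is a component of $G^0$ on $Z$, and so has coefficient $\delta$ in $B''$. Therefore
$$
G_{\red}\cdot P^{n-1}\le P^n/\delta.
$$

Choose on $W$ a K\"ahler form $\kappa$ in a class $\omega-F_0$, with $F_0$ effective. Put $p=P+\tau\kappa$, with $0<\tau\le\epsilon$. Since $P^n>0$, we can take $\tau$ so small that the four bounds in Proposition~\ref{seq}.d) hold with $\Lambda=2(1+t)+\delta^{-1}$. This constant does not depend on $j$.

\emph{Step 5: conclusion.} Restore the index, and set
\begin{align*}
\epsilon'_j&=3(1+t)\epsilon_j+\tau_j,\\
\Xi_j&=(1+t)(M_j+N^*_j)+G_j+\tau_jF_{0,j},\\
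R_j&=(1+t)\tilde R_j+\tau_j(\kappa_j+[F_{0,j}]).
\end{align*}
We check the hypotheses of Proposition~\ref{seq} for the current $(1+t)R$, the numbers $\epsilon'_j$, and $c=1/t$.

We have $(1+t)\alpha+\epsilon'_j\omega=p_j+\Xi_j$ and $R_j\to(1+t)R$. By \eqref{G}, $(1+t)H_j\ge G_j+G_j/t$. So \eqref{H} gives $R_j\ge[\Xi_j+G_j/t]$, and a) holds. If $R'_j\ge[\Xi_j]$, then $R'_j\ge(1+t)[M_j]$. Every limit point of $R'_j/(1+t)$ then belongs to $\cC$, which proves b). Conditions c) and d) were verified in Step 4. We conclude that
$$
G_j\cdot p_j^{n-1}/p_j^n\to0.
$$

The class $p_j+G_j=(1+t)P^*_j+\tau_j\kappa_j$ is K\"ahler. Fix $b>1$. By Lemma~\ref{vol}, $p_j+G_j-bG_j$ is pseudo-effective for large $j$. Add the effective divisor $\Xi_j-G_j$, push forward to $Y_1$, and use $\ord_EG_j\ge1$. Letting $j\to\infty$, we find that $(1+t)\alpha-bE$ is pseudo-effective on $Y_1$. This is impossible for large $b$.
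\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Both sides are homogeneous, so we may assume $\alpha=K_X+\{T\}+\gamma$. Fix a current $S\in K_X+\{T\}$. For $r\ge1$ we have
$$
r\alpha=K_X+\{T\}+\bigl(\gamma+(r-1)\alpha\bigr).
$$
Theorem~\ref{key} and the subadditivity of $\sigma$ give
$$
r\,\nu(R_{\min}(\alpha),E)\le\nu(S,E)+\sigma(\gamma,E)+(r-1)\sigma(\alpha,E).
$$
Divide by $r$ and let $r\to\infty$. We obtain $\nu(R_{\min}(\alpha),E)\le\sigma(\alpha,E)$, and the opposite inequality always holds. For the last statement, take for $E$ the exceptional divisor of the blow-up of a point.
\end{proof}

\section{Injectivity for nef line bundles}

We use the following result~\cite[Theorem 1.3]{GM}. Let $(F,h_F)$ and $(M,h_M)$ be line bundles with semipositive singular metrics on a compact K\"ahler manifold. Suppose $h_F=h_M^a\,h_B$, where $a>0$ and $h_B$ is the singular metric of an effective divisor $B$. Then a nonzero section of $M$, bounded with respect to $h_M$, induces injections
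$$
H^q(X,K_X\otimes F\otimes\cJ(h_F))\to H^q(X,K_X\otimes F\otimes M\otimes\cJ(h_Fh_M)).
$$

\begin{proof}[Proof of Theorem~\ref{inj}]
Let $h$ be a metric with minimal singularities on $M=\cO_X(D)$. The section defining $D$ is bounded with respect to $h$. By Theorem~\ref{main}, $h$ has zero Lelong numbers. Since $F=L-K_X\sim_\Q B+\frac1mD$, it carries the metric $h_F=h^{1/m}h_B$.

By Skoda's theorem, all powers of $h$ are locally integrable. Also $\cJ((1+\epsilon)B)=\cJ(B)$ for small $\epsilon>0$. H\"older's inequality then gives $\cJ(h_F)=\cJ(h_Fh)=\cJ(B)$, and the result above applies.
\end{proof}

\subsection{Applications}

\begin{cor}
Let $X$ be a compact K\"ahler manifold with $K_X$ pseudo-effective. Let $H$ be a nef line bundle such that $cH-K_X$ is pseudo-effective for some $c>0$. Let $D\in|mH|$, with $m\ge1$. Then the restriction
$$
H^q(X,\cO_X(K_X+H+D))\to H^q(D,\cO_D(K_X+H+D))
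$$
is surjective for all $q$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{inj} with $B=0$, and use the long exact sequence.
\end{proof}

\begin{cor}[Extension from the non-klt locus]
In Theorem~\ref{inj}, suppose $(X,B)$ is klt. Let $0<c<1/m$ be rational, and let $Y$ be the subspace defined by $\cJ(B+cD)$. Then
$$
H^q(X,\cO_X(L))\to H^q(Y,\cO_Y(L))
$$
is surjective for all $q$.
\end{cor}

\begin{proof}
Replacing $D$ by a multiple, and keeping $cD$ fixed, we may assume $c\le1$. Then
$$
\cJ(B+cD)\subseteq\cO_X\subseteq\cJ(B+cD)\otimes\cO_X(D).
$$
We have $L\sim_\Q K_X+(B+cD)+(1-cm)H$. By Theorem~\ref{inj}, the composite inclusion, twisted by $L$, is injective on cohomology. So the first inclusion is too.
\end{proof}

\begin{cor}[Hard Lefschetz]
Let $H$ be a nef line bundle of adjoint type. Then the wedge product with $\omega^q$ defines a surjection
$$
H^0(X,\Omega_X^{n-q}\otimes H)\to H^q(X,K_X\otimes H)
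$$
for all $q$.
\end{cor}

\begin{proof}
For a semipositive singular metric $h$, this holds after tensoring both sheaves with $\cJ(h)$, by~\cite{DPS01}. By Theorem~\ref{main}, we can take $\cJ(h)=\cO_X$.
\end{proof}

\begin{cor}
Let $(X,B)$ be a normal compact K\"ahler klt pair with $K_X+B$ pseudo-effective, and $\gamma$ a pseudo-effective Bott--Chern class. Suppose $\alpha=K_X+B+\gamma$ is nef. Then on a K\"ahler log resolution $\pi\colon Y\to X$, the class $\pi^*\alpha$ contains a current with zero Lelong numbers.
\end{cor}

\begin{proof}
Write $K_Y+B_Y=\pi^*(K_X+B)+A$, with $B_Y$ a klt boundary and $A$ effective and exceptional. Then $\pi^*\alpha+A$ is of adjoint type. By Theorem~\ref{main}, it contains a current $R$ with $\nu(R,E)\le\ord_EA$ for all $E$. On a normal space, psh functions extend across subsets of codimension two. Hence $R-[A]$ is positive, and it has the required property.
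\end{proof}

The next example shows that we can drop neither of the two pseudo-effectivity assumptions from Theorem~\ref{main}.

\begin{exmp}\label{serre}
Let $X$ be the ruled surface defined by the non-split extension of $\cO$ by $\cO$ on an elliptic curve. Let $C$ be the section with $C^2=0$. Then $C$ is nef, $-K_X\sim2C$, and $[C]$ is the only current in its class~\cite[Example 1.7]{DPS94}. So the conclusion of Theorem~\ref{main} fails for $C=K_X+3C$. Here $T=0$ and $\gamma=3C$ is pseudo-effective, but $K_X$ is not. Injectivity fails too, for $H=2C$ and $D=C$: the map $H^1(X,\cO_X)\to H^1(X,\cO_X(C))$ is zero.

Now let $f\colon X'\to X$ be a smooth finite cover with $K_{X'}$ ample. Pushing forward, we see that every current in the nef class $f^*C$ is supported by $f^{-1}(C)$, hence has a positive Lelong number. Here $K_{X'}$ is pseudo-effective, but $cf^*C-K_{X'}$ is not, for any $c$.
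\end{exmp}

\section{Questions}

Our proof needs the measure $\mu$ to have finite mass. It gives no information on the following case when $K_X$ is not pseudo-effective, unless the class is of adjoint type for another reason.

\begin{question}
Let $T$ be a current such that $(1-\epsilon)T$ is klt for all $0<\epsilon<1$. Suppose $K_X+\{T\}$ is nef. Does it contain a current with zero Lelong numbers?
\end{question}

\begin{question}
Let $(X,B)$ be log smooth, with coefficients in $[0,1]$. Let $H$ be nef of adjoint type, and $L\sim_\Q K_X+B+H$. Let $D\in|mH|$ contain no log canonical center of $(X,B)$. Is $H^q(X,\cO_X(L))\to H^q(X,\cO_X(L+D))$ injective for all $q$?
\end{question}

\end{document}
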